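\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\un}{\mathbf 1}
\newcommand{\gl}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\mathsf p}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Correlations of white noise KdV]{Space-time correlations and soliton trajectories\\ for the KdV equation with white noise data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the large scale behavior of the Korteweg--de Vries flow on the line started from white noise. Under ballistic scaling the solution converges to a Gaussian field, and its two-point function takes the form $t^{-1}\mathfrak f(x/t)$ for an explicit probability density $\mathfrak f$. Every eigenfunction of the Lax operator travels at the velocity $-4\gl-1/\gamma(\gl)$, where $\gl$ is its eigenvalue and $\gamma$ is the Lyapunov exponent, and it has Brownian fluctuations with an explicit variance. This confirms the predictions of generalized hydrodynamics for this model. The proofs rest on an exact form of the Goldsheid--Molchanov--Pastur formula: white noise conditioned to have a given eigenvalue is white noise into which one soliton has been inserted.
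\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Zakharov~\cite{Zak} suggested in 1971 that a solution of the Korteweg--de Vries equation
\begin{equation}\label{KdV}
\partial_t q=-q'''+6qq'
\end{equation}
containing many solitons should be treated as a gas, and El~\cite{El} extended this kinetic description to dense gases. It is now part of \emph{generalized hydrodynamics}, see~\cite{Spohn,BDE}. For an integrable system in equilibrium, this theory makes three predictions~\cite{El,Doyon,DBD,GHKV}:
\begin{enumerate}
\item each soliton has a deterministic \emph{effective velocity};
\item fluctuations split into \emph{normal modes} carried at these velocities, so that correlations have the ballistic form $t^{-1}\mathfrak f(x/t)$;
\item each soliton deviates from its straight line by a Brownian motion.
\end{enumerate}

The natural equilibrium state of \eqref{KdV} on the line is white noise. Killip, Murphy and Vi\c san~\cite{KMV} constructed the dynamics in this state and conjectured that it is mixing. Zhang and Liu~\cite{ZL} have recently proved their conjecture. Mixing is a qualitative property: it identifies neither the scale on which correlations spread nor their shape. In this article we prove (1), (2) and (3) for white noise KdV, with explicit formulas. We are not aware of an earlier proof of (2) or (3) for a nonlinear partial differential equation.

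Let us describe the method. The Lax operator $-\partial_x^2+q$ is the continuous Anderson Hamiltonian, and its localized eigenfunctions play the role of solitons. Dumaz and Labb\'e~\cite{DL} based their study of this operator on a formula going back to Goldsheid, Molchanov and Pastur~\cite{GMP}, which represents a typical eigenfunction as the concatenation of a forward and a backward diffusion. We apply this idea on the whole line, to a diffusion that also records the $L^2$ mass of the solution. This diffusion is reversible up to a sign. As a consequence, the potential seen by the concatenation is exactly a white noise into which one eigenvalue has been inserted by a B\"acklund transformation.

This gives an integration by parts formula, like that of a Poisson process, in which the derivative is the effect of adding one soliton. Adding a soliton commutes with KdV. The covariance between an observable at time $t$ and a normal mode at time $0$ is therefore determined by the position of \emph{one} soliton at time $t$, for which a law of large numbers suffices. An identity for Airy functions then shows that the normal modes account for the whole variance. No estimate on the rate of mixing in time is needed.

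We now discuss earlier work. Predictions of this type have been proved for hard rods, see~\cite{Spohn82}, and for the box-ball system, see~\cite{OSS}. The closest results concern the Toda lattice. Aggarwal~\cite{Agg} located its quasiparticles at the centers of the Lax eigenvectors and proved (1) in a range of thermal states, by analyzing an approximate scattering relation. Aggarwal and Nicoletti~\cite{AN1,AN2} went on to treat fluctuations and the hydrodynamic limit. For positions of solitons in multi-soliton solutions of KdV, see~\cite{Doyon2}.

Two ingredients of our approach have counterparts in~\cite{ZL}, where a marked spectral measure is shown to be invariant under double commutation at positive eigenvalues, and these deformations are shown to be compatible with the regularized flows of~\cite{KMV}. We need a transformation that creates an eigenvalue, at any energy, together with its exact phase, and we do not use the results of~\cite{ZL}. Lemma~\ref{L:Langevin} is a Burke property in the spirit of~\cite{OY,CS}. Section~\ref{S:GMP} starts with a variant of spectral averaging~\cite{Kotani}. The uniqueness argument of Section~\ref{S:flow} is borrowed from the dressing method, see~\cite{SW}, and our central limit theorem follows Stein's method for Poisson functionals~\cite{PSTU}.

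\section{Main results}

Let $\Omega$ be the set of distributions $q=B'$, with $B:\R\to\R$ continuous and $B(0)=0$, equipped with locally uniform convergence of $B$. Let $\P$ be the law of white noise, under which $B$ is a two-sided Brownian motion, and set $S_xq=q(\cdot+x)$. Almost surely, $\cH_q=-\partial_x^2+q$ is self-adjoint with simple pure point spectrum~\cite{Minami,DL2}. We write $\gl_i$ for its eigenvalues, $\varphi_i$ for its normalized eigenfunctions and $g(x;\zeta)$ for the diagonal of the kernel of $(\cH_q-\zeta)^{-1}$.

We use the following facts from~\cite[Sections 6 and 7]{KMV}. There is a sequence of complex numbers $k_j\to\infty$, with $\Re k_j/|k_j|$ and $|\Im k_j^2|$ bounded below by a positive constant. There are $\P$-preserving groups $(\Phi^j_t)_{t\in\R}$ and $(\Phi_t)_{t\in\R}$ whose trajectories are a.s.\ continuous in $H^{-1}_{\rm loc}$. The trajectories of $\Phi^j$ solve, in integrated form,
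\begin{equation}\label{Hk}
\partial_tq=\Re\big(16k_j^5\,g'(\cdot\,;-k_j^2)+4k_j^2\,q'\big),
\end{equation}
and $\Phi^j_tq\to\Phi_tq$ in probability, as distributions, for every $t$. The group $\Phi$ is the \emph{KdV flow}.

For $\gl\in\R$, set
\begin{equation}\label{defm}
m(\gl)=\sqrt{2\pi}\int_0^\infty e^{-2\gl s-s^3/6}\frac{ds}{\sqrt s},\qquad N=\frac1m,\qquad \nu=-\frac{m'}{2m},\qquad n=N'=2\nu N.
\end{equation}
Then $n$ is the density of states and $\nu=2\gamma$ is twice the Lyapunov exponent~\cite{DL}. Define
\begin{equation}\label{defv}
v(\gl)=-4\gl-\frac2{\nu(\gl)},\qquad \mathfrak f(v(\gl))=\frac{4\,\nu(\gl)^2\,n(\gl)}{|v'(\gl)|}.
\end{equation}
Since $m$ is log-convex, $v'\le-4$, so $v$ is a smooth bijection of $\R$. Lemma~\ref{L:sum} shows that $\mathfrak f$ is a probability density.

Our first result concerns the field $X_L(\chi)=L^{-1/2}\la q,\chi(\cdot/L)\ra$, where $\chi\in C_c^\infty(\R)$. All test functions are real.

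\begin{theorem}[Space-time correlations]\label{T:corr}
As $L\to\infty$, the variables $X_L(\chi)\circ\Phi_{Lt}$, indexed by $(\chi,t)$, converge in finite-dimensional distributions and in covariance to the centered Gaussian field with covariance
\[
\int_\R\mathfrak f(u)\int_\R\chi_1(x+ut_1)\,\chi_2(x+ut_2)\,dx\,du .
\]
\end{theorem}

In this weak sense, $\E[q(t,x)q(0,0)]\sim t^{-1}\mathfrak f(x/t)$. For the linear equation $\partial_tq=-q'''$ the corresponding limit is a Dirac mass, so $\mathfrak f$ is entirely due to the nonlinearity. Laplace's method in \eqref{defm} gives $\mathfrak f(u)\sim\frac{3\sqrt3}{\pi}|u|^{-5/2}$ as $u\to-\infty$, and $\log\mathfrak f(u)\sim-u^{3/2}/3$ as $u\to+\infty$.

Our second result gives the meaning of $v$. If $\gl$ is an eigenvalue of $\cH_{\Phi_tq}$ with normalized eigenfunction $\varphi$, let $U_\gl(t)$ be the median of $\varphi(x)^2dx$.

\begin{theorem}[Effective velocities]\label{T:vel}
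For each $t$, almost surely $\cH_{\Phi_tq}$ and $\cH_q$ have the same eigenvalues. Almost surely, every eigenvalue $\gl$ satisfies $U_\gl(t)/t\to v(\gl)$ as $t\to\infty$ along the integers.
\end{theorem}

As $\gl\to-\infty$ we have $v\sim4|\gl|$, the speed of an isolated soliton. As $\gl\to+\infty$ we have $v\sim-12\gl$, the group velocity of linear waves with wave number $2\sqrt\gl$.

We turn to the normal modes. For fixed $\gl\in\R$, there is a.s.\ a solution $\psi_\gl\not\equiv0$ of $-\psi''+q\psi=\gl\psi$ that is square integrable at $-\infty$. It is unique up to a factor, and we take it real. Put
\[
y_\gl(x)=\psi_\gl(x)\Big(\int_{-\infty}^x\psi_\gl^2\Big)^{-1/2}.
\]
For $G\in C_c^\infty(\R^2)$, define
\[
Z_L(G)=\frac1{\sqrt L}\int_\R\Big(\sum_iG\big(\gl_i,\tfrac xL\big)\varphi_i(x)^2-\int_\R G\big(\gl,\tfrac xL\big)\,2N(\gl)\,y_\gl(x)^2\,d\gl\Big)dx .
\]
The first term counts the solitons, and the second measures the room available to them. Let $\mathfrak H=L^2(\R^2,n(\gl)\,d\gl\,d\xi)$.

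\begin{theorem}[Normal modes]\label{T:modes}
As $L\to\infty$, the field $Z_L$ converges in finite-dimensional distributions and in covariance to the centered Gaussian field with covariance $\la G_1,G_2\ra_{\mathfrak H}$. Moreover, with $G_t(\gl,\xi)=G(\gl,\xi+tv(\gl))$,
\[
Z_L(G)\circ\Phi_{Lt}-Z_L(G_t)\longrightarrow0\quad\text{in }L^2(\P).
\]
\end{theorem}

For the last result, introduce the probability measures
\[
\pi_\gl(dy,dw)=2N(\gl)\exp\big(-2w^2-2\gl y^2-y^6/6\big)\,dy\,dw
\]
on $\R^2$ and, for $\gl\ne\mu$, the kernel
\begin{equation}\label{defK}
K(\gl,\mu)=\iint\log\Big(1+\frac{\big(w\tilde y-y\tilde w-\frac12y\tilde y(y^2+\tilde y^2)\big)^2}{(\gl-\mu)^2}\Big)\pi_\gl(dy,dw)\,\pi_\mu(d\tilde y,d\tilde w).
\end{equation}
It plays the role of the dressed scattering shift of~\cite{DBD,GHKV}.

\begin{theorem}[Brownian fluctuations]\label{T:BM}
For every $\gl\in\R$,
\[
\mathcal D(\gl)=\frac1{\nu(\gl)^2}\int_\R K(\gl,\mu)^2\,|v(\gl)-v(\mu)|\,n(\mu)\,d\mu\in(0,\infty).
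\]
Select an eigenvalue $\gl$ of $\cH_q$ by any measurable, possibly randomized, rule. As $L\to\infty$, jointly with $\gl$ and in finite-dimensional distributions,
\[
\Big(\frac{U_\gl(Lt)-Lt\,v(\gl)}{\sqrt L}\Big)_{t\ge0}\Longrightarrow\big(\sqrt{\mathcal D(\gl)}\,\mathcal B(t)\big)_{t\ge0},
\]
where $\mathcal B$ is a standard Brownian motion independent of $\gl$.
\end{theorem}

Section~\ref{S:diff} introduces the diffusions and the insertion of an eigenvalue. Section~\ref{S:strategy} states three intermediate results and deduces Theorems~\ref{T:corr}, \ref{T:vel} and~\ref{T:modes} from them. The remaining sections are described at its end.

\section{The diffusions}\label{S:diff}

\subsection{Weyl solutions and double commutation}

A \emph{solution at energy $\zeta$} is a $C^1$ function $f$ with $-f''+qf=\zeta f$, where $qf=(Bf)'-Bf'$. The pair $(f,f'-Bf)$ solves a linear system with coefficients polynomial in $B$. Hence solutions depend continuously on $q\in\Omega$ in $C^1_{\rm loc}$, and the algebraic identities below need only be checked for smooth $q$.

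Write $W(f,h)=f'h-fh'$. If $f$ and $h$ have energies $\gl$ and $\zeta$, then $W(f,h)'=(\zeta-\gl)fh$.

Fix a countable dense set $\mathcal Z\subset\C\setminus\R$ containing the points $-k_j^2$. Call $q$ \emph{tame} if, for each $\zeta\in\mathcal Z$, there are nonzero solutions $\psi_\pm$ such that $(\psi_\pm,\psi_\pm')$ decays exponentially at $\pm\infty$. White noise is a.s.\ tame by Oseledets' theorem, since the Lyapunov exponent is positive off the real axis. A tame potential is in the limit point case at both ends. Indeed, if $f$ were square integrable at $+\infty$ with $W(f,\psi_+)=1$, then $(f\psi_+)'=1+2f\psi_+'$ would contradict the integrability of $f\psi_+$.

For tame $q$ and any $\zeta\notin\R$, let $\psi_\pm$ be the solutions that are square integrable at $\pm\infty$, normalized by $W(\psi_-,\psi_+)=1$. The functions $u_\pm(x;\zeta)=\psi_\pm'/\psi_\pm$ are holomorphic in $\zeta$, and
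\[
\pm\frac{\Im u_\pm}{\Im\zeta}>0,\qquad g=\psi_+\psi_-=\frac1{u_--u_+},\qquad g'=g\,(u_-+u_+).
\]

We recall the double commutation formulas~\cite{GT}, which are verified by differentiation. Let $\psi$ be a real solution at energy $\gl\in\R$, let $\tau>0$ satisfy $\tau'=\psi^2$, and put $q^\sharp=q-2(\log\tau)''\in\Omega$. Then $\psi/\tau$ is a solution for $q^\sharp$ at energy $\gl$. For $\zeta\ne\gl$, the map
\begin{equation}\label{sharp}
f\longmapsto f^\sharp=f-\frac{\psi\,W(\psi,f)}{(\zeta-\gl)\,\tau}
\end{equation}
sends solutions for $q$ at energy $\zeta$ to solutions for $q^\sharp$, and preserves their Wronskians.

\subsection{A Langevin diffusion}

With $\psi$ and $\tau$ as above, $y=\psi/\sqrt\tau$ satisfies
\begin{equation}\label{Lang}
y''+2y^2y'+\gl y+\tfrac14y^5=qy.
\end{equation}
Conversely, every solution of \eqref{Lang} has this form, with $\tau=\exp\int_0^xy^2$. In particular solutions do not explode forward in $x$. Since $y$ is $C^1$, the It\^o and pathwise readings of \eqref{Lang} agree.

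Fix $\gl\in\R$. We write $\psi=\psi_\gl$, $y=y_\gl$ and
\[
I(x)=\int_{-\infty}^x\psi^2,\qquad w=y',\qquad \p=\psi'/\sqrt I=w+y^3/2 .
\]
The overall sign of $y$ will never matter.

\begin{lemma}[Invariant measure and reversal]\label{L:Langevin}
\leavevmode
\begin{enumerate}
\item Almost surely $\psi$ exists, and $(y,w)$ is, up to its sign, a stationary solution of \eqref{Lang} with marginal $\pi_\gl$. We have $\E y^2=\nu$ and $\E y^6=1-4\gl\nu$, and $\sup_{[0,1]}(|y|+|w|)$ has all moments. Moreover $I(x)=e^{\nu x+o(|x|)}$, and $(\psi,\psi')$ decays exponentially at $-\infty$.
\item The potential $D_\gl q=q-2(y^2)'$ is a white noise. Its restriction to $(-\infty,0]$ is independent of $\pm(y,w)(0)$, and $y(-\,\cdot)$ solves \eqref{Lang} with potential $(D_\gl q)(-\,\cdot)$.
\end{enumerate}
\end{lemma}

\begin{proof}
With $e=2w^2+2\gl y^2+y^6/6$, the generator of \eqref{Lang} is
\[
\big(w\partial_y-(\gl y+\tfrac14y^5)\partial_w\big)+\tfrac12\exp(e)\,\partial_w\big(y^2\exp(-e)\,\partial_w\big).
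\]
The first term is antisymmetric in $L^2(\pi_\gl)$ and odd under the flip $w\mapsto-w$. The second is symmetric and even. Multiply the first term by a smooth cutoff function of $e$, and the coefficient $y^2$ by its square. These symmetries persist, and the semigroup now preserves $C_c^\infty$, so its adjoint is its conjugate by the flip. Since there is no explosion, the cutoff can be removed. Thus $\pi_\gl$ is invariant, and a two-sided stationary solution $\hat y$ has the same law as $\hat y(-\,\cdot)$.

Let $q$ be the noise driving $\hat y$, and let $\hat I=\exp\int_0^x\hat y^2$. By stationarity $\hat I(-\infty)=0$. The function $\hat y\sqrt{\hat I}$ is a solution at energy $\gl$ whose square is $\hat I'$, so it is square integrable at $-\infty$, and $\hat y=\pm y$. The two moments follow from \eqref{defm} and an integration by parts. The bound on the supremum follows from the equation and the Burkholder--Davis--Gundy inequality. The asymptotics follow from the ergodic theorem and the Borel--Cantelli lemma.

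Subtracting $4y^2y'$ from both sides of \eqref{Lang} gives the last claim of (2). The zeros of $y$ are isolated, so the potential in \eqref{Lang} is determined by $y$. Hence $(\hat y(-\,\cdot),(D_\gl q)(-\,\cdot))$ has the law of $(\hat y,q)$, which proves (2).
\end{proof}

\subsection{Inserting an eigenvalue}

Fix a smooth probability density $\theta$ supported in $[-1,1]$. Given $a\in\R$, normalize $\psi$ so that $\ell=\log I$ satisfies $\la\theta,\ell\ra=a$. Note that $\ell'=y^2$. Set
\[
M=\frac I{1+I},\qquad T_{\gl,a}q=q-2\big(\log(1+I)\big)''=q-2(My^2)',\qquad\varphi=\frac\psi{1+I}.
\]
Then $\varphi^2=M'=y^2M(1-M)$. So $\varphi$ is a normalized eigenfunction for $T_{\gl,a}q$ with eigenvalue $\gl$, and its median is the zero of $\ell$. For fixed $x$, the change of variable $a\mapsto M(x)\in(0,1)$ gives
\begin{equation}\label{dM}
\varphi(x)^2\,da=y(x)^2\,dM(x).
\end{equation}
The variable $H_x=\la\theta(\cdot-x)-\theta,\ell\ra$ does not depend on $a$. It satisfies $H_x/x\to\nu$ a.s.\ and in $L^1$ as $|x|\to\infty$, and
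\begin{equation}\label{ST}
S_xT_{\gl,a}q=T_{\gl,a+H_x}S_xq .
\end{equation}

\section{Strategy of proof}\label{S:strategy}

\subsection{The GMP formula on the line}

Define the $\sigma$-finite measure
\[
\Q(dq,d\gl,da)=\P(dq)\,2N(\gl)\,d\gl\,da .
\]

\begin{proposition}[GMP formula]\label{P:GMP}
For every measurable $F\ge0$,
\[
\E\sum_iF(q,\gl_i)=\int F(T_{\gl,a}q,\gl)\,d\Q .
\]
\end{proposition}

In particular, a property that holds for $\P$-a.e.\ $q$ holds $\Q$-a.e.\ for $T_{\gl,a}q$. Conversely, a property that holds $\Q$-a.e.\ for $(T_{\gl,a}q,\gl)$ holds a.s.\ for all the pairs $(q,\gl_i)$.

\subsection{Motion of the inserted eigenvalue}

For fixed $\gl$, define
\[
\mathfrak j=4\p^2+8\gl y^2-2qy^2,\qquad A_t=\int_0^t\la\theta,\mathfrak j\ra\circ\Phi_s\,ds .
\]
Here $\la\theta,qy^2\ra$ is a centered It\^o integral. By Lemma~\ref{L:Langevin},
\[
\E\la\theta,\mathfrak j\ra=1+\E y^6+8\gl\nu=2+4\gl\nu=-\nu v .
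\]

\begin{proposition}[Insertion commutes with KdV]\label{P:flow}
For each $t$,
\begin{equation}\label{comm}
\Phi_tT_{\gl,a}q=T_{\gl,a+A_t}\Phi_tq\qquad\Q\text{-a.e.}
\end{equation}
For each $t,x,\gl$, almost surely $\Phi_tS_x=S_x\Phi_t$ and
\begin{equation}\label{cons}
A_t\circ S_x-A_t=H_x\circ\Phi_t-H_x .
\end{equation}
\end{proposition}

By Birkhoff's theorem, $A_t/t$ converges as $t\to\pm\infty$. By \eqref{cons} the limit is invariant under translations, so it is constant:
\begin{equation}\label{LLN}
A_t/t\longrightarrow-\nu(\gl)v(\gl)\qquad\text{a.s.\ and in }L^1 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T:vel}]
By \eqref{comm} and Proposition~\ref{P:GMP}, a.s.\ every eigenvalue at time $0$ is an eigenvalue at time $t$. The group property gives the converse.

For the initial condition $T_{\gl,a}q$, the point $U_\gl(t)$ is the zero of an increasing function whose average against $\theta(\cdot-x)$ is
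\begin{equation}\label{lbar}
\bar\ell_t(x)=a+A_t+H_x\circ\Phi_t .
\end{equation}
So $U_\gl(t)$ lies within distance $1$ of the zero of $\bar\ell_t$. Fix a rational $\xi$. By \eqref{LLN} and the invariance of $\P$, we have $\bar\ell_t(t\xi)/t\to\nu(\xi-v)$ in probability. For integer $t\geq1$, \eqref{cons} shows that $\bar\ell_t(t\xi)-a$ is the Birkhoff sum of $A_1+H_\xi\circ\Phi_1$ for the map $S_\xi\Phi_1$. The convergence is therefore almost sure. Hence $U_\gl(t)/t\to v(\gl)$ holds $\Q$-a.e., and Proposition~\ref{P:GMP} concludes the proof.
\end{proof}

\subsection{Integration by parts}\label{SS:ibp}

From now on, $L\to\infty$ along an arbitrary sequence. Let $\P^{\gl,x}$ be the measure $\nu(\gl)^{-1}\varphi(x)^2\,\P(dq)\,da$. By \eqref{dM} it is a probability measure, under which $q$ has density $y_\gl(x)^2/\nu(\gl)$ and $M(x)$ is uniform and independent of $q$. Put
\[
\nabla F=F(T_{\gl,a}q)-F(q).
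\]
Apply Proposition~\ref{P:GMP} to the first term of $Z_L(G)$, and \eqref{dM} to the second. Each term has $L^1$ norm at most $\sqrt L\iint|G|\,n$, and for bounded measurable $F$,
\begin{equation}\label{ibp}
\E[F\,Z_L(G)]=\iint G(\gl,\xi)\;\E^{\gl,L\xi}\big[\sqrt L\,\nabla F\big]\;n(\gl)\,d\gl\,d\xi .
\end{equation}

We say that a family $(F_L)$ has \emph{symbol} $\sigma$ if
\[
\E^{\gl,L\xi}\big|\sqrt L\,\nabla F_L-\sigma(\gl,\xi)\big|^2\longrightarrow0\quad\text{for a.e.\ }(\gl,\xi),
\]
and $\E^{\gl,L\xi}|\sqrt L\,\nabla F_L|^2$ is essentially bounded on compact sets of $(\gl,\xi)$, uniformly in $L$.

We say that a family $(\Psi_L)$ of $\P$-preserving maps has \emph{displacement} $d:\R\to\R$ if there are functions $a_L(q,\gl)$ such that $\Psi_LT_{\gl,a}q=T_{\gl,a+a_L}\Psi_Lq$ holds $\Q$-a.e., and $a_L/L\to-\nu(\gl)d(\gl)$ in probability for a.e.\ $\gl$. The identity has displacement $0$. By \eqref{comm} and \eqref{LLN}, $\Phi_{Lt}$ has displacement $tv$.

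\begin{proposition}[Cost of an insertion]\label{P:cost}
If $\Psi_L$ has displacement $d$, then $X_L(\chi)\circ\Psi_L$ has symbol $-2\nu(\gl)\chi(\xi+d(\gl))$, and $Z_L(G)\circ\Psi_L$ has symbol $G(\gl,\xi+d(\gl))$.
\end{proposition}

\begin{lemma}\label{L:Stein}
The variables $Z_L(G)$ are in $L^2(\P)$. If $F_L\in L^2(\P)$ has symbol $\sigma$, then $\E[F_LZ_L(G)]\to\la\sigma,G\ra_{\mathfrak H}$. Under every probability measure absolutely continuous with respect to $\P$, $Z_L(G)$ converges in law to $\mathcal N(0,\|G\|_{\mathfrak H}^2)$.
\end{lemma}

\begin{proof}
Write $Z=Z_L(G)$, which has symbol $G$. Apply \eqref{ibp} with $F$ the truncation of $Z$ at $\pm R$. Truncation is $1$-Lipschitz, so the right side is bounded uniformly in $R$, and $Z\in L^2$ by monotone convergence. Truncating $F_L$ in the same way shows that \eqref{ibp} holds for $F_L$. This gives the second claim.

Let $\phi_L(s)=\E e^{isZ}$. By \eqref{ibp} and Taylor's formula, locally uniformly in $s$,
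\[
\phi_L'(s)=-s\,\E\Big[e^{isZ}\iint G(\gl,\xi)^2\,\frac{y_\gl(L\xi)^2}{\nu(\gl)}\,n(\gl)\,d\gl\,d\xi\Big]+o(1).
\]
The double integral tends to $\|G\|^2_{\mathfrak H}$ in $L^1$ by the ergodic theorem. Thus $\phi_L'=-s\|G\|_{\mathfrak H}^2\phi_L+o(1)$, which proves the convergence under $\P$.

Finally, $Z\circ S_x-Z=Z_L\big(G(\cdot,\cdot-x/L)-G\big)$ has $L^1$ norm $O(|x|L^{-1/2})$. So for any probability density $F$ we have $\E[Fe^{isZ}]=\E[(F\circ S_x)e^{isZ}]+o(1)$. Average over $x\in[0,R]$, then let $L\to\infty$ and $R\to\infty$. The ergodic theorem replaces $F$ by $1$.
\end{proof}

For $\sigma\in\mathfrak H$, write $F_L\approx\sigma$ if there are test functions $G_l\to\sigma$ in $\mathfrak H$ such that
\[
\lim_{l\to\infty}\limsup_{L\to\infty}\|F_L-Z_L(G_l)\|_{L^2(\P)}=0 .
\]
This relation is linear. Since $\|Z_L(G)\|_2\to\|G\|_{\mathfrak H}$, Lemma~\ref{L:Stein} gives two further properties.
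\begin{itemize}
\item[(A)] If $F_L\approx\sigma$, then $\|F_L\|_2\to\|\sigma\|_{\mathfrak H}$, and $F_L\Rightarrow\mathcal N(0,\|\sigma\|_{\mathfrak H}^2)$ under every probability measure absolutely continuous with respect to $\P$. By linearity, finitely many such families converge jointly and in covariance.
\item[(B)] If $F^l_L\approx\sigma_l$ and $\lim_l\limsup_L\|F_L-F_L^l\|_2=0$, then $(\sigma_l)$ is Cauchy in $\mathfrak H$ and $F_L\approx\lim_l\sigma_l$.
\end{itemize}

\begin{lemma}\label{L:rep}
Let $\Psi_L$ have displacement $d$. Then
\[
X_L(\chi)\circ\Psi_L\approx-2\nu(\gl)\chi(\xi+d(\gl)).
\]
If $F_L\approx\sigma$, then $F_L\circ\Psi_L\approx\sigma(\gl,\xi+d(\gl))$.
\end{lemma}

\begin{proof}
Suppose that a family $F_L$ has symbol $\sigma\in\mathfrak H$ and that $\|F_L\|_2\to\|\sigma\|_{\mathfrak H}$. Expanding the square and using Lemma~\ref{L:Stein}, we find $\|F_L-Z_L(G)\|_2\to\|\sigma-G\|_{\mathfrak H}$ for every $G$. Hence $F_L\approx\sigma$.

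This applies to $Z_L(G)\circ\Psi_L$, because $\Psi_L$ preserves $\P$ and the shear $\xi\mapsto\xi+d(\gl)$ preserves the norm of $\mathfrak H$. The second claim follows by (B). It also applies to $X_L(\chi)\circ\Psi_L$. Indeed, the variance of this variable is $\|\chi\|_2^2$, while the squared norm of its symbol is $\|\chi\|_2^2\int4\nu^2n$, and $\int4\nu^2n=1$ by Lemma~\ref{L:sum}.
\end{proof}

\begin{proof}[Proofs of Theorems~\ref{T:corr} and~\ref{T:modes}]
Take $\Psi_L=\Phi_{Lt}$ in Lemma~\ref{L:rep}. We obtain
\[
X_L(\chi)\circ\Phi_{Lt}\approx-2\nu(\gl)\chi(\xi+tv(\gl)),\qquad Z_L(G)\circ\Phi_{Lt}-Z_L(G_t)\approx0 .
\]
Also $Z_L(G)\approx G$. Both theorems follow from (A) and the change of variable $u=v(\gl)$.
\end{proof}

Propositions~\ref{P:GMP}, \ref{P:flow} and~\ref{P:cost} are proved in Sections~\ref{S:GMP}, \ref{S:flow} and~\ref{S:cost}. Theorem~\ref{T:BM} is proved in Section~\ref{S:BM}. The appendix contains three results about white noise at a fixed time, which rely only on Section~\ref{S:diff} and on the cited literature.

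\section{GMP formula}\label{S:GMP}

\subsection{Forward and backward diffusions}

Fix $\gl\in\R$. For $s>0$ and $u\in\R$, let $\eta$ be a white noise on $[0,\infty)$, and let $Y$ solve \eqref{Lang} with potential $\eta$ and
\[
Y(0)^2=s,\qquad Y'(0)/Y(0)=u+s/2 .
\]
Let $\Gamma_{s,u}$ be the law of $\eta-2(Y^2)'$. It is weakly continuous in $(s,u)$. Put
\[
\cE(s,u)=2s(u+s/2)^2+2\gl s+s^3/6 .
\]

Let $s_-=y(0)^2$ and $u_-=\psi'(0)/\psi(0)$, so that $w(0)=y(0)(u_--s_-/2)$. By Lemma~\ref{L:Langevin}(1), the pair $(s_-,-u_-)$ has density $2Ne^{-\cE}$. By Lemma~\ref{L:Langevin}(2), given this pair, the restriction of $q(-\,\cdot)$ to $[0,\infty)$ has law $\Gamma_{s_-,-u_-}$.

Define $(s_+,u_+)$ in the same way from the solution that is square integrable at $+\infty$. By reflection it has density $2Ne^{-\cE}$, and given $(s_+,u_+)$ the right half of $q$ has law $\Gamma_{s_+,u_+}$. The two halves are independent. We identify a potential with the pair formed by its reflected left half and its right half.

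\subsection{Proof of Proposition~\ref{P:GMP}}

\emph{Step 1: eigenfunctions as concatenations.} Let $F\ge0$ be bounded and continuous on $\Omega$, and set
\[
\Xi_\gl(u,u')=4N^2\iint e^{-\cE(s_-,-u)-\cE(s_+,u')}\,(\Gamma_{s_-,-u}\otimes\Gamma_{s_+,u'})[F]\,ds_-\,ds_+ .
\]
This continuous function is the density of $(u_-,u_+)$ under $F\,d\P$. We claim that
\begin{equation}\label{GMP1}
\E\Big[F\sum_i\varphi_i(0)^2\,\delta_{\gl_i}(d\gl)\Big]=\Big(\int\Xi_\gl(u,u)\,du\Big)d\gl .
\end{equation}

For $\eps>0$, the function
\[
h_\eps(\zeta)=\E\Big[\frac F{u_-(0;\zeta)-u_+(0;\zeta)-i\eps}\Big]
\]
is bounded and holomorphic in the upper half-plane. For each real $\gl$, a.s.\ $u_\pm(0;\gl+i0)=u_\pm$. Indeed, $\gl$ is an eigenvalue of the half-line operator with boundary condition $f'(0)=u_\pm f(0)$, so the Weyl function $\mp1/(u_\pm(0;\zeta)-u_\pm)$ of that operator blows up as $\zeta\to\gl$ vertically. Poisson's formula now gives
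\[
\Im h_\eps(\zeta)=\int\frac{\Im\zeta}{|\gl-\zeta|^2}\iint\frac{\eps/\pi}{(u-u')^2+\eps^2}\,\Xi_\gl(u,u')\,du\,du'\,d\gl .
\]

We let $\eps\to0$. Given $s_-$, the variable $u_-$ is Gaussian with variance $1/(4s_-)$, so its density is at most $\E\sqrt{s_-}\le\sqrt\nu$. The inner double integral is therefore at most $\|F\|_\infty\sqrt{\nu(\gl)}$, and it converges to $\int\Xi_\gl(u,u)du$. Since $\nu^3\le\E y^6\le1+4|\gl|\nu$, dominated convergence applies on the right.

On the left, the fraction is dominated by $\|F\|_\infty/|\Im u_-(0;\zeta)|$. This is integrable by the ergodic theorem, because $\Im\zeta/|\Im u_-(x;\zeta)|$ is the derivative of $\log\int_{-\infty}^x|\psi_-|^2$, which grows at most linearly. So the left side tends to $\E[F\Im g(0;\zeta)]$. Finally $\Im g(0;\zeta)=\sum_i\varphi_i(0)^2\,\Im\zeta/|\gl_i-\zeta|^2$, see~\cite{DL2}, and a measure is determined by its Poisson integral. This proves \eqref{GMP1}.

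\emph{Step 2: the concatenation is an insertion.} Let $q$ be a white noise, with $s=y(0)^2$ and $u_0=\psi'(0)/\psi(0)$. Insert $\gl$ with a prescribed value $M(0)=M_0\in(0,1)$, and call the result $q^\sharp$. Set
\[
Y_+=\frac\psi{\sqrt{1+I}}=\sqrt M\,y,\qquad Y_-=\frac{\psi/I}{\sqrt{1+1/I}}=\sqrt{1-M}\,y .
\]
Then
\[
q^\sharp=q-2(Y_+^2)'=D_\gl q+2(Y_-^2)' .
\]
The function $Y_+$ solves \eqref{Lang} with potential $q$. The function $\psi/I$ is a solution for $D_\gl q$, and $(1/I)'=-(\psi/I)^2$. So $Y_-(-\,\cdot)$ solves \eqref{Lang} with potential $(D_\gl q)(-\,\cdot)$. Moreover $Y_\pm'/Y_\pm=\varphi'/\varphi\pm Y_\pm^2/2$.

By Lemma~\ref{L:Langevin}, the left half of $D_\gl q$, the right half of $q$ and the pair $(s,u_0)$ are independent. Hence, given $(s,u_0)$, the law of $q^\sharp$ is $\Gamma_{s_-,-u}\otimes\Gamma_{s_+,u}$, where now
\[
s_-=(1-M_0)s,\qquad s_+=M_0s,\qquad u=\varphi'(0)/\varphi(0)=u_0-s_+ .
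\]
We have $s\,ds\,du_0\,dM_0=ds_-\,ds_+\,du$. Expanding the polynomials gives
\[
\cE(s_-+s_+,-u-s_+)=\cE(s_-,-u)+\cE(s_+,u).
\]
Together with \eqref{dM}, these identities yield
\[
2N\int\E\big[\varphi(0)^2F(T_{\gl,a}q)\big]da=2N\int_0^1\E\big[sF(q^\sharp)\big]dM_0=\int\Xi_\gl(u,u)\,du .
\]

Compare with \eqref{GMP1}. By a monotone class argument,
\[
\E\sum_i\varphi_i(x)^2F(q,\gl_i)=\int\varphi(x)^2F(T_{\gl,a}q,\gl)\,d\Q
\]
for $x=0$ and all measurable $F\ge0$. By \eqref{ST} this holds for every $x$. Integrating in $x$ completes the proof.\qed

\section{Insertion commutes with the flow}\label{S:flow}

\subsection{The regularized flows}

Fix $k=k_j$, and set $z=-k^2$, $\alpha=16k^5$ and $c=4\Re k^2$. Unless another energy is indicated, $g$, $\psi_\pm$ and $u_\pm$ are taken at $z$. Introduce
\[
\mathsf G=\begin{pmatrix}-g'/2&g\\-\psi_+'\psi_-'&g'/2\end{pmatrix},\qquad\mathsf n=\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad
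\mathsf A_\zeta=\begin{pmatrix}0&1\\q-\zeta&0\end{pmatrix},
\]
\[
\mathsf L(\zeta)=\frac{\alpha\mathsf G}{4(z-\zeta)}+\frac{\overline{\alpha\mathsf G}}{4(\bar z-\zeta)}+\frac{\Re(\alpha g)}2\,\mathsf n .
\]
The matrix $\mathsf G$ has eigenvectors $(\psi_\pm,\psi_\pm')$ with eigenvalues $\mp\frac12$. So it evolves in $x$ by conjugation with the transfer matrix, that is, $\mathsf G'=[\mathsf A_z,\mathsf G]$. Since $\mathsf A_\zeta=\mathsf A_z+(z-\zeta)\mathsf n$, a direct computation gives
\begin{equation}\label{ZC}
\mathsf L'-[\mathsf A_\zeta,\mathsf L]=\Re(\alpha g')\,\mathsf n .
\end{equation}

Call a path $Q:\R\to\Omega$ a \emph{regular solution} if:
\begin{itemize}
\item[(a)] $Q(0)$ is tame, and $Q(s)$ is tame for a.e.\ $s$;
\item[(b)] for each $t>0$, the integral $\int_{-t}^t\sup_{[x,x+1]}\|\mathsf G(\cdot,s)\|\,ds$ is finite for all $x$, and is $o(|x|)$ as $|x|\to\infty$;
\item[(c)] $Q(t)=Q(0)+\int_0^t\Re(\alpha g'(\cdot,s))\,ds$ for all $t$.
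\end{itemize}
Almost surely, $Q(t)=S_{-ct}\Phi^j_tq$ is a regular solution. Indeed, (c) is \eqref{Hk}, and (a) holds because each $Q(s)$ is a white noise. The variable $\sup_{[0,1]}\|\mathsf G\|$ has all moments, by Lemma~\ref{L:Ric} and the usual bounds for the linear SDE solved by the transfer matrix. The Borel--Cantelli lemma then gives (b).

For a regular solution and $\zeta\notin\{z,\bar z\}$, let $\mathsf R(x,t;\zeta)$ solve $\partial_t\mathsf R=\mathsf L\mathsf R$ with $\mathsf R(x,0;\zeta)=\mathrm{Id}$. It has determinant $1$, and it is holomorphic in $\zeta$, including at $\zeta=\infty$.

\begin{lemma}[Transport and uniqueness]\label{L:uniq}
The matrix $\mathsf R(\cdot,t;\zeta)$ maps solutions $(f,f')$ for $Q(0)$ to solutions for $Q(t)$. It preserves exponential decay at either end, locally uniformly in $t$. Two regular solutions with the same initial value coincide.
\end{lemma}

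\begin{proof}
Let $\mathsf T_t(x)$ be the transfer matrix of $Q(t)$ from $0$ to $x$ at energy $\zeta$. By (b) and (c), $t\mapsto Q(t)-Q(0)$ is absolutely continuous with values in the continuous functions on any compact interval. Duhamel's formula and \eqref{ZC} give, for a.e.\ $t$,
\[
\partial_t\mathsf T(x)=\mathsf T(x)\int_0^x\Re(\alpha g')\,\mathsf T^{-1}\mathsf n\mathsf T=\mathsf T(x)\int_0^x(\mathsf T^{-1}\mathsf L\mathsf T)'=\mathsf L(x)\mathsf T(x)-\mathsf T(x)\mathsf L(0).
\]
Hence $\mathsf R(x,t)\mathsf T_0(x)=\mathsf T_t(x)\mathsf R(0,t)$, which is the first claim. The second holds because $\|\mathsf R(x,t)\|\le e^{o(|x|)}$ by (b).

Fix $x$, and take $\zeta\in\mathcal Z$ with $0<|\zeta-z|\le|\Im z|/2$. Whenever $Q(s)$ is tame, the first two claims give
\[
\mathsf R(x,s;\zeta)\binom1{u_\pm(x,0;\zeta)}=c_\pm(s)\binom1{u_\pm(x,s;\zeta)},
\]
where $c_\pm(s)$ denotes the first entry of the left side. We have $gu_\pm(z)-g'/2=\mp\frac12$ and $|g|\,|\Im u_\pm(z)|\le1$. By the Schwarz--Pick lemma,
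\[
|u_\pm(\zeta)-u_\pm(z)|\le C|\zeta-z|\,|\Im u_\pm(z)|.
\]
Reading off the first row of $\mathsf L$, we obtain for a.e.\ $s$
\begin{equation}\label{cpm}
\partial_sc_\pm=\Big(\mp\frac\alpha{8(z-\zeta)}+O(1)\Big)c_\pm ,
\end{equation}
where the bound on the $O(1)$ depends only on $\alpha$ and $z$.

Let $Q_1,Q_2$ be regular solutions with the same initial value, both tame at time $t$. Set $\mathsf V(\zeta)=\mathsf R_1\mathsf R_2^{-1}(x,t;\zeta)$. It sends $(1,u_{2,\pm})$ to $(c_{1,\pm}/c_{2,\pm})(1,u_{1,\pm})$. The singular terms of \eqref{cpm} cancel in these ratios, and $u_{2,+}(z)\ne u_{2,-}(z)$. So $\mathsf V$ is bounded near $z$, first on $\mathcal Z$ and then everywhere by continuity. By conjugation it is bounded near $\bar z$.

Liouville's theorem gives $\mathsf V\equiv\mathsf V(\infty)$, which has the form $\mathrm{Id}+\beta(x)\mathsf n$. Thus $u_{1,\pm}=u_{2,\pm}+\beta$, and the two potentials have the same diagonal Green's function. This function determines $u_-=(g'+1)/(2g)$, and hence the potential $u_-'+u_-^2+\zeta$. So $Q_1(t)=Q_2(t)$ for a.e.\ $t$, and for all $t$ by continuity.
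\end{proof}

Fix $\gl\in\R$. For a real solution $\psi$ at energy $\gl$, set
\[
J_0=\frac{W(\psi,\psi_+)\,W(\psi,\psi_-)}{2(z-\gl)^2},\qquad\text{so that}\qquad J_0'=\frac{\psi\,(g\psi'-g'\psi/2)}{z-\gl}.
\]
For $\psi=\psi_\gl$, define $\mathfrak j^j=\Re(\alpha J_0)/I+cy^2$ and $A^j_t=\int_0^t\la\theta,\mathfrak j^j\ra\circ\Phi^j_s\,ds$.

\begin{lemma}\label{L:commk}
Proposition~\ref{P:flow} holds with $\Phi^j$ and $A^j$ in place of $\Phi$ and $A$.
\end{lemma}

\begin{proof}
Translates of regular solutions are regular, so $\Phi^j_t$ commutes with $S_x$.

Let $Q(t)=S_{-ct}\Phi^j_tq$. Normalize $\psi_\gl$ according to $a$, and transport it by $\mathsf R(\cdot,t;\gl)$. By Lemma~\ref{L:uniq}, the result $\psi(t)$ is a real solution for $Q(t)$ that decays exponentially at $-\infty$. The first row of $\mathsf L$ gives $\partial_t\psi^2=\Re(\alpha J_0)'$. Since $|J_0|\le C\|\mathsf G\|(\psi^2+\psi'^2)$, condition (b) allows us to integrate from $-\infty$:
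\begin{equation}\label{dtI}
\partial_tI=\Re(\alpha J_0).
\end{equation}

We claim that $Q^\sharp(t)=Q(t)-2(\log\tau(t))''$, with $\tau=1+I$, is a regular solution. The map $(f,f')\mapsto(f^\sharp,(f^{\sharp})')$ defined by \eqref{sharp} has determinant $1$, and its norm is bounded by a polynomial in $|y|$ and $|w|$. By Lemma~\ref{L:Langevin} it preserves exponential decay, at time $0$ and at a.e.\ time. This gives (a). The same map conjugates $\mathsf G$ to $\mathsf G^\sharp$, so (b) follows from moment bounds as before. Finally, \eqref{sharp} gives
\[
g^\sharp=\psi_+^\sharp\psi_-^\sharp=g-\frac{2J_0'}\tau+\frac{2J_0\tau'}{\tau^2}=g-2\Big(\frac{J_0}\tau\Big)' ,
\]
which together with \eqref{dtI} is (c).

By Proposition~\ref{P:GMP}, the path $S_{-ct}\Phi^j_tT_{\gl,a}q$ is also a regular solution, $\Q$-a.e. It has the same initial value, so it equals $Q^\sharp(t)$. Therefore
\[
\Phi^j_tT_{\gl,a}q=T_{\gl,\la\theta,\ell_t\ra}\Phi^j_tq,\qquad\text{where }\ell_t(x)=\log I(t,x+ct).
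\]
By \eqref{dtI}, $\partial_t\ell_t=\mathfrak j^j\circ\Phi^j_t$ in the sense of distributions. Testing against $\theta$ gives \eqref{comm}, and testing against $\theta(\cdot-x)-\theta$ gives \eqref{cons}.
\end{proof}

\subsection{Proof of Proposition~\ref{P:flow}}

Write $u_-=k+r_-$ and $u_+=-k-r_+$, and put $r=r_--r_+$. The Riccati equations read $\mp r_\pm'+2kr_\pm+r_\pm^2=q$. Therefore
\[
\frac{2k}g=4k^2+2q-r'-r_-^2-r_+^2 .
\]
Moreover
\[
\frac{W(\psi,\psi_+)W(\psi,\psi_-)}I=g\,(\p-u_+y)(\p-u_-y)=g\,(\p-ry/2)^2-\frac{y^2}{4g}.
\]
With $\beta=(1+\gl/k^2)^{-2}$, we deduce that
\[
\mathfrak j^j=\Re\Big(8\beta kg\,(\p-ry/2)^2+4k^2(1-\beta)y^2-\beta\,(2q-r'-r_-^2-r_+^2)\,y^2\Big).
\]
As $j\to\infty$, we have $\beta\to1$ and $4k^2(1-\beta)\to8\gl$. By Lemma~\ref{L:Ric}, $r_\pm\to0$ and $kg\to\frac12$ in every $L^p(\P)$. Since $\la\theta,r'y^2\ra=-\int r\,(\theta y^2)'$, it follows that $\la\theta,\mathfrak j^j\ra\to\la\theta,\mathfrak j\ra$ in $L^1(\P)$.

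For bounded continuous cylinder functions $F$, we have $F\circ\Phi^j_t\to F\circ\Phi_t$ in $L^1$. All these maps preserve $\P$, so this extends to every $F\in L^1$. It then holds in probability for every measurable $F$ with values in a separable metric space. In particular $A^j_t\to A_t$ in $L^1$. So \eqref{cons} and the commutation with $S_x$ pass to the limit.

To obtain \eqref{comm}, replace $\Q$ by an equivalent probability measure. The law of $T_{\gl,a}q$ is absolutely continuous with respect to $\P$, so $\Phi^j_tT_{\gl,a}q\to\Phi_tT_{\gl,a}q$ in probability. The distribution $T_{\gl,a}q$ is a continuous function of $(q,y_\gl^2,a)\in\Omega\times C(\R)\times\R$. Hence $T_{\gl,a+A^j_t}\Phi^j_tq\to T_{\gl,a+A_t}\Phi_tq$ in probability as well.\qed

\section{The cost of an insertion}\label{S:cost}

\subsection{Effect on the other energies}

Fix $\gl$, and let $\tau$ be either $I$ or $1+I$. Let $f$ be a real solution at a real energy $\mu\ne\gl$, square integrable at $-\infty$, and put $\omega(x)=\int_{-\infty}^x\psi f$. In the limit point case $W(\psi,f)$ vanishes at $-\infty$, so $W(\psi,f)=(\mu-\gl)\omega$. Then \eqref{sharp} gives
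\begin{equation}\label{norms}
f^\sharp=f-\frac{\psi\omega}\tau,\qquad\int_{-\infty}^x(f^\sharp)^2=\int_{-\infty}^xf^2-\frac{\omega^2}\tau,\qquad W\Big(\frac\psi\tau,f^\sharp\Big)=\frac{(\mu-\gl)\,\omega}\tau .
\end{equation}
Let $e^\gl_x$ be $\psi_\gl\un_{(-\infty,x]}$ normalized in $L^2$, and set
\[
\rho(x)=\rho_{\gl,\mu}(x)=\la e^\gl_x,e^\mu_x\ra\in(-1,1).
\]
By \eqref{norms}, the function $I_\mu(x)=\int_{-\infty}^x\psi_\mu^2$ is transformed as follows:
\begin{equation}\label{Imu}
I_\mu\mapsto I_\mu(1-M\rho^2)\ \text{ under }T_{\gl,a},\qquad I_\mu\mapsto I_\mu(1-\rho^2)\ \text{ under }D_\gl .
\end{equation}

Since $I(+\infty)=\infty$, the energy $\gl$ is not an eigenvalue for $q$, and $e^\gl_x\to0$ weakly as $x\to\infty$. So with $\tau=1+I$, each $\varphi_i^\sharp$ is a normalized eigenfunction for $T_{\gl,a}q$, and
\begin{equation}\label{phisharp}
(\varphi_i^\sharp)^2=\varphi_i^2-\big(M\la e^\gl_x,\varphi_i\ra^2\big)' .
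\end{equation}
Apart from $\varphi$, there are no others. Indeed, apply the mirror image of \eqref{norms} to $T_{\gl,a}q$, with the solution $\varphi$ and the function $\int_x^\infty\varphi^2=1/(1+I)$. This transformation returns $q$, and it sends eigenfunctions at energies $\mu\ne\gl$ to nonzero square integrable solutions.

\begin{lemma}\label{L:K}
The variable $-\log(1-\rho_{\gl,\mu}(0)^2)$ has mean $K(\gl,\mu)$. For $\gl,\mu$ in a compact set, its $L^p$ norm is at most $C_p(1+|\log|\gl-\mu||)$. For $h\in C_c(\R)$, the stationary process
\[
b_h(x)=\sum_ih(\gl_i)\la e^\gl_x,\varphi_i\ra^2+\int h(\mu)\log\big(1-\rho_{\gl,\mu}(x)^2\big)\,2N(\mu)\,d\mu
\]
is centered.
\end{lemma}

\begin{proof}
Let $(\tilde y,\tilde w)$ be the diffusion at energy $\mu$ associated with $D_\gl q$. The last identity of \eqref{norms}, with $\tau=I$ and $f=\psi_\mu$, reads
\[
(w-y^3/2)\,\tilde y-y\,(\tilde w+\tilde y^3/2)=\frac{(\mu-\gl)\,\rho}{\sqrt{1-\rho^2}} .
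\]
So $-\log(1-\rho^2)$ is the integrand of \eqref{defK}. By Lemma~\ref{L:Langevin}, $(y,w)(0)$ and $(\tilde y,\tilde w)(0)$ are, up to signs, independent with laws $\pi_\gl$ and $\pi_\mu$. This proves the first two claims.

The sum in $b_h$ is bounded by $\|h\|_\infty$, by Bessel's inequality. We compute its mean with Proposition~\ref{P:GMP}. Insert an eigenvalue $\mu$, whose eigenfunction has mass $M_0$ on $(-\infty,0]$. By \eqref{norms} with the roles of $\gl$ and $\mu$ exchanged, the squared scalar product of this eigenfunction with the new vector $e^\gl_0$ is
\[
\frac{M_0(1-M_0)\,\rho(0)^2}{1-M_0\,\rho(0)^2}.
\]
Its integral against $da=dM_0/(M_0(1-M_0))$ is $-\log(1-\rho(0)^2)$. Hence $\E b_h(0)=0$.
\end{proof}

\subsection{Proof of Proposition~\ref{P:cost}}

Fix $(\gl,\xi)$, with $\gl$ outside the exceptional null set, and put $\xi_*=\xi+d(\gl)$. We first let $q$ have law $\P$, and we choose $a$ so that $M(L\xi)$ is uniform and independent of $q$. We will prove convergence in probability, and bounds in every $L^p$ that are locally uniform in $\gl$. This suffices, since the density $y_\gl(L\xi)^2/\nu$ of $\P^{\gl,L\xi}$ is bounded in $L^2$.

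By the ergodic theorem $a/L\to-\nu\xi$, so that $(a+a_L)/L\to-\nu\xi_*$ in probability. From now on, $y$, $\rho$, $\varphi_i$ and $b_h$ refer to the white noise $\Psi_Lq$, and $\ell$, $M$ and $\varphi$ refer to the insertion $T_{\gl,a+a_L}\Psi_Lq$. The ergodic theorem gives $\ell(Lx)/L\to\nu(x-\xi_*)$ in probability, whence
\begin{equation}\label{step}
M(Lx)\longrightarrow\un_{\{x>\xi_*\}}\quad\text{in probability, for }x\ne\xi_* .
\end{equation}

For the first family,
\[
\sqrt L\,\nabla\big(X_L(\chi)\circ\Psi_L\big)=2\int\chi'(x)\,M(Lx)\,y(Lx)^2\,dx .
\]
This is bounded in every $L^p$. By \eqref{step} and the ergodic theorem, it converges to $2\nu\int_{\xi_*}^\infty\chi'=-2\nu\chi(\xi_*)$.

For the second family, set $h_x=\partial_xG(\cdot,x)$. By \eqref{Imu}, \eqref{phisharp} and an integration by parts,
\begin{align*}
\sqrt L\,\nabla\big(Z_L(G)\circ\Psi_L\big)={}&\int G(\gl,x/L)\,\varphi(x)^2dx+\int M(Lx)\sum_ih_x(\gl_i)\la e^\gl_{Lx},\varphi_i\ra^2\,dx\\
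&+\iint h_x(\mu)\log\big(1-M(Lx)\rho_{\gl,\mu}(Lx)^2\big)\,2N(\mu)\,d\mu\,dx .
\end{align*}
The first two terms are bounded by a constant. The third is bounded in every $L^p$ by Lemma~\ref{L:K}, since $|\log(1-M\rho^2)|\le|\log(1-\rho^2)|$.

By \eqref{step}, the first term converges to $G(\gl,\xi_*)$. The law of $\rho(Lx)^2$ does not depend on $L$, so \eqref{step} and the same domination allow us to replace $M(Lx)$ by $\un_{\{x>\xi_*\}}$ in the other two terms. Their sum becomes $\int_{\xi_*}^\infty b_{h_x}(Lx)\,dx$. Approximate $x\mapsto h_x$ uniformly by step functions. Since each $b_h$ is centered, the ergodic theorem shows that this integral tends to $0$ in $L^1$.\qed

\section{Brownian fluctuations}\label{S:BM}

Fix $\gl\in\R$. The inserted soliton follows a level line of $\ell$, and $\ell'=y^2$. We therefore study
\[
V_L(\chi)=L^{-1/2}\int\chi(x/L)\big(y_\gl(x)^2-\nu(\gl)\big)dx .
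\]
By Lemma~\ref{L:var}, $\|V_L(\chi)\|_2\le C\|\chi\|_2$. In this section, elements of $\mathfrak H$ are written as functions of $(\mu,\xi)$.

\subsection{Expansion in normal modes}

We use the map $D=D_\gl$ as an auxiliary dynamics. Under it, $y^2$ is both the current of $q$ and a conserved density.

\begin{lemma}\label{L:V}
For compactly supported $\chi\in L^2(\R)$, we have $V_L(\chi)\approx-K(\gl,\mu)\chi(\xi)$.
\end{lemma}

\begin{proof}
Let $\mu\neq\gl$ and $M_\mu=I_\mu/(1+I_\mu)$. By \eqref{Imu},
\[
DT_{\mu,a}q=q-2\Big(\log\big[(1+I_\mu)\,I_\gl\,(1-M_\mu\rho^2)\big]\Big)''=Dq-2\Big(\log\big[1+I_\mu(1-\rho^2)\big]\Big)'' .
\]
So $DT_{\mu,a}=T_{\mu,a+A}D$, where $A=\la\theta,\log(1-\rho^2)\ra$ has mean $-K(\gl,\mu)$. The map $D$ preserves $\P$ and commutes with translations. By \eqref{Imu}, $A\circ S_x-A=H_x\circ D-H_x$, with $H_x$ taken at energy $\mu$. As in \eqref{LLN}, the Birkhoff averages of $A$ converge to its mean. Thus $D^{\lfloor\eps L\rfloor}$ has displacement $\eps K(\gl,\mu)/\nu(\mu)$. For $\chi\in C_c^\infty$, Lemma~\ref{L:rep} gives
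\[
F^\eps_L:=\frac{X_L(\chi)\circ D^{\lfloor\eps L\rfloor}-X_L(\chi)}{2\eps}\approx-\frac{\nu(\mu)}\eps\Big(\chi\Big(\xi+\frac{\eps K(\gl,\mu)}{\nu(\mu)}\Big)-\chi(\xi)\Big).
\]
As $\eps\to0$, the right side converges pointwise to $-K(\gl,\mu)\chi'(\xi)$.

By the definition of $D$, we have $X_L(\chi)\circ D-X_L(\chi)=2V_L(\chi')/L$. Hence
\begin{equation}\label{Feps}
F^\eps_L=\frac1{\eps L}\sum_{0\le i<\lfloor\eps L\rfloor}V_L(\chi')\circ D^i .
\end{equation}
Let $\psi^+$ be the solution at energy $\gl$ that is square integrable at $+\infty$. Put
\begin{equation}\label{defW}
I^+(x)=\int_x^\infty(\psi^+)^2,\qquad y^+=\frac{\psi^+}{\sqrt{I^+}},\qquad\mathcal W=\frac{W(\psi,\psi^+)}{\sqrt{I\,I^+}} .
\end{equation}
Then $(\log\mathcal W^2)'=(y^+)^2-y^2$. For the potential $Dq$ we may take $\psi^+=\psi/I$ and $I^+=1/I$, so $(y^+)^2\circ D=y^2$. Therefore
\[
y^2\circ D-y^2=-(\log\mathcal W^2)'\circ D .
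\]
After an integration by parts, Lemma~\ref{L:var} gives $\|V_L(\chi')\circ D-V_L(\chi')\|_2\le C/L$. By \eqref{Feps}, $\limsup_L\|F^\eps_L-V_L(\chi')\|_2\le C\eps$.

Property (B) now proves the lemma for $\chi'$. Derivatives of test functions are dense in $L^2(\R)$, so a second application of (B) concludes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{T:BM}}

Write $\nu=\nu(\gl)$ and $v=v(\gl)$. Recall \eqref{lbar}, and define $h$ by
\[
\bar\ell_t(x)=a+\nu\,(x-vt)+h_t(x).
\]
Then $h$ does not depend on $a$, and $h_0(0)=0$. By \eqref{cons},
\[
h_t(x)-h_0(x)=\int_0^t\big(\la\theta(\cdot-x),\mathfrak j\ra+\nu v\big)\circ\Phi_s\,ds .
\]
By Lemma~\ref{L:var} and Minkowski's inequality, the average of $h_{Lt}-h_0$ over $[0,RL]$ has $L^2$ norm at most $Ct\sqrt{L/R}$. Now average over $x\in[0,RL]$ the decomposition
\[
h_{Lt}(Ltv)=\big[h_{Lt}(Ltv)-h_{Lt}(x)\big]+\big[h_{Lt}(x)-h_0(x)\big]-\big[h_0(0)-h_0(x)\big].
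\]
Let $\Theta_R$ be the distribution function of the uniform law on $[0,R]$. We obtain
\[
\frac{h_{Lt}(Ltv)}{\sqrt L}=V_L\big(\Theta_R-\un_{(tv,\infty)}\big)\circ\Phi_{Lt}-V_L\big(\Theta_R-\un_{(0,\infty)}\big)+O_{L^2}\Big(\frac t{\sqrt R}+\frac1{\sqrt L}\Big),
\]
where the error $1/\sqrt L$ comes from removing the convolution with $\theta$. Apply Lemmas~\ref{L:V} and~\ref{L:rep}, and then (B) as $R\to\infty$. Since $\Theta_R\to0$ pointwise,
\[
\frac{h_{Lt}(Ltv)}{\sqrt L}\approx\sigma_t(\mu,\xi):=K(\gl,\mu)\big(\un_{\{\xi>t(v(\gl)-v(\mu))\}}-\un_{\{\xi>0\}}\big).
\]
In particular $\sigma_t\in\mathfrak H$, so $\mathcal D(\gl)<\infty$. It is positive because $K>0$. For $s,t\ge0$,
\[
\la\sigma_s,\sigma_t\ra_{\mathfrak H}=\nu^2\,\mathcal D(\gl)\min(s,t).
\]
By (A), the process $h_{Lt}(Ltv)/(\nu\sqrt L)$ converges in finite-dimensional distributions to a Brownian motion with variance $\mathcal D(\gl)$. This holds under every probability measure absolutely continuous with respect to $\P$.

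For fixed $r\in\R$, Lemma~\ref{L:var} gives
\[
\frac{\bar\ell_{Lt}(Ltv+r\sqrt L)}{\sqrt L}-\nu r-\frac{h_{Lt}(Ltv)}{\sqrt L}\longrightarrow0\quad\text{in probability.}
\]
The function $\bar\ell_{Lt}$ is increasing, its zero is within distance $1$ of $U_\gl(Lt)$, and the last fraction is tight. So for the initial condition $T_{\gl,a}q$,
\[
\frac{U_\gl(Lt)-Ltv}{\sqrt L}+\frac{h_{Lt}(Ltv)}{\nu\sqrt L}\longrightarrow0\quad\text{in probability.}
\]

Finally, let $\gl$ be an eigenvalue selected as in the theorem. The joint law of the potential and of $\gl$ is absolutely continuous with respect to $\E\sum_i\delta_{(q,\gl_i)}$. By Proposition~\ref{P:GMP}, it is the law of $(T_{\gl,a}q,\gl)$ under a probability measure absolutely continuous with respect to $\Q$. Given $(\gl,a)$, the law of $q$ is then absolutely continuous with respect to $\P$, so the convergence above applies. It remains to integrate over $(\gl,a)$.\qed

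\appendix

\section{Technical results}

\subsection{A sum rule}

\begin{lemma}\label{L:sum}
We have $\int_\R4\nu^2n\,d\gl=1$.
\end{lemma}

\begin{proof}
Integrating the derivative of $\sqrt s\,e^{-2\gl s-s^3/6}$ gives $m'''+16\gl m'+8m=0$. Hence $mm''-m'^2/2+8\gl m^2$ is constant. As $\gl\to+\infty$, Watson's lemma gives $m=\pi\gl^{-1/2}(1+O(\gl^{-3}))$, and likewise for the derivatives, so the constant is $8\pi^2$. Equivalently,
\[
\nu'=\nu^2+4\gl-4\pi^2N^2 .
\]
Together with $N'=2\nu N$, this shows that $4\nu^2n$ is the derivative of
\[
2\nu^2N+8\Big(\frac{\pi^2N^3}3-\gl N+\int_{-\infty}^\gl N\Big).
\]
This function vanishes at $-\infty$. At $+\infty$, we have $\nu^2N\to0$ and $\pi^2N^3/3-\gl N=-\frac2{3\pi}\gl^{3/2}+o(1)$.

By~\cite[9.11.4]{DLMF}, $m(\gl)=2^{1/3}\pi^2(\mathrm{Ai}^2+\mathrm{Bi}^2)(-2^{2/3}\gl)$. Let $\vartheta$ be the Airy phase, defined by $\tan\vartheta=\mathrm{Ai}/\mathrm{Bi}$ and $\vartheta(+\infty)=0$. It satisfies $\vartheta'=-1/(\pi(\mathrm{Ai}^2+\mathrm{Bi}^2))$, and $\vartheta(-x)=\frac23x^{3/2}+\frac\pi4+o(1)$ as $x\to\infty$, see~\cite[\S9.8]{DLMF}. Therefore
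\[
\int_{-\infty}^\gl N=\frac{\vartheta(-2^{2/3}\gl)}{2\pi}=\frac2{3\pi}\gl^{3/2}+\frac18+o(1),
\]
and the function above tends to $1$ at $+\infty$.
\end{proof}

\subsection{The Riccati diffusion at complex energy}

\begin{lemma}\label{L:Ric}
At energy $-k_j^2$, the variables $u_\pm(0)$ and $g(0)$ have all moments. As $j\to\infty$, $u_\pm(0)\pm k_j\to0$ and $k_jg(0)\to\frac12$ in $L^p(\P)$ for every $p<\infty$.
\end{lemma}

\begin{proof}
Write $k=k_j$, $\kappa=\Re k$ and $\eta=\Im k^2$. By conjugation, assume $\eta>0$. Discarding finitely many terms of the sequence, assume $\kappa\ge2$. Below, $c$ and $C$ are positive constants independent of $j$, and $c\le\eta\le C\kappa^2$.

The process $u=u_-$ is adapted, stationary and ergodic, and $du=(k^2-u^2)dx+dB$. Put
\[
r=u-k,\qquad b=\Im u>0,\qquad\mathcal V=\eta|r|^2/b .
\]
We have $b'=\eta-2b\Re u$. By It\^o's formula, $\mathcal V$ has drift $-2\kappa\mathcal V-(\eta/b)(\mathcal V-1)$, and its quadratic variation grows at rate at most $4\mathcal V\eta/b$. So the drift of $e^{\mathcal V/4}$ is at most
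\[
e^{\mathcal V/4}\Big(-\frac{\kappa\mathcal V}2-\frac\eta{8b}(\mathcal V-2)\Big).
\]
If $b\le\frac12\Im k$, then $|r|\ge\frac12\Im k=\eta/(4\kappa)$. Hence in all cases $1/b\le C\kappa^2(1+\mathcal V)$, and the drift is at most $C\kappa^4-\kappa\mathcal Ve^{\mathcal V/4}/2$. Integrate over $[0,x]$ on the event $\{\mathcal V(0)\le R\}$, take expectations after localization, and let $x\to\infty$. The ergodic theorem and Fatou's lemma give
\[
\E e^{\mathcal V/4}\le C\kappa^3 .
\]

Since $b\le|r|+\eta/(2\kappa)$, we have $|r|\le C(1+\mathcal V)$. Also $|g|\le1/b$. This proves the finiteness of the moments, together with
\[
\|r\|_p+\|\mathcal V\|_p\le C_p\log\kappa,\qquad\P(|r|>\kappa/2)\le Ce^{-c\kappa}.
\]
By stationarity $\E[b\Re u]=\eta/2$. Since $\Re u\ge\kappa/2$ outside the last event, $\E b\le C\eta/\kappa$. Hence
\[
\E|r|\le(\E\mathcal V\;\E b/\eta)^{1/2}\le C(\log\kappa/\kappa)^{1/2},
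\]
and $\|r\|_p\to0$ by interpolation. The same holds for $r_+=-u_+-k$ by reflection.

Finally $kg-\frac12=-g(r+r_+)/2$. We have $|g|\le1/\kappa$ outside an event of probability $Ce^{-c\kappa}$, and $|g|\le C\kappa^2(1+\mathcal V)$ always. This gives the last claim.
\end{proof}

\subsection{A variance bound}

\begin{lemma}\label{L:var}
Fix $\gl\in\R$, and let $F$ be one of $y^2$,\, $\mathfrak j$ and $\log\mathcal W^2$, with $\mathcal W$ as in \eqref{defW}. Then $\operatorname{Var}\la\chi,F\ra\le C\|\chi\|_2^2$ for all compactly supported $\chi\in L^2(\R)$.
\end{lemma}

\begin{proof}
The term $qy^2$ of $\mathfrak j$ is handled by It\^o's isometry. It remains to treat $F\in\{y^2,\p^2,\log\mathcal W^2\}$. We show that resampling $q$ outside $[-R,R]$ changes $F(0)$ by at most $Ce^{-cR}$ in $L^2$. The covariance of $F$ then decays exponentially, which implies the claim.

We use~\cite[Lemma 7.2]{DL}, which states the following. For every $\delta>0$ there is $s>0$ such that, uniformly over real solutions at energy $\gl$ with a deterministic unit initial vector $(f,f')(0)$,
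\[
\E\sup_{x\ge0}\exp\Big(s\big|\log(f^2+f'^2)(x)-\nu x\big|-s\delta x\Big)\le C .
\]

Fix a small $\eps>0$ and take $R$ large. The estimates below hold outside an event of probability $Ce^{-cR}$. Hats denote quantities after resampling. Normalize $\Psi=(\psi,\psi')$ and $\hat\Psi$ to be unit vectors at $0$. Their directions at $-R$ are independent of the noise on $[-R,0]$, so the quoted lemma gives
\[
|\Psi(x)|+|\hat\Psi(x)|\le e^{\gamma x+\eps R},\qquad-R\le x\le0 .
\]
Their Wronskian is constant on $[-R,0]$. Evaluating it at $-R$ gives, for a suitable choice of sign, $|\Psi(0)-\hat\Psi(0)|\le2e^{-2\gamma R+2\eps R}$. The same lemma, started at $-R/2$, bounds the transfer matrices from $0$ to any $x\in[-R/2,0]$ by $e^{\gamma R+\eps R}$. So $|\psi-\hat\psi|\le2e^{-\gamma R+3\eps R}$ on this interval.

Next, $I=|\Psi|^2/(y^2+\p^2)$, and $(y,\p)$ has a bounded density and all moments. Hence $I(-R/2)\le e^{-\gamma R+3\eps R}$ and $I(0)\ge e^{-\eps R}$, and the same holds for $\hat I$. It follows that $|I(0)-\hat I(0)|\le e^{-\gamma R+5\eps R}$. For $\eps$ small enough, the vector $(y,\p)(0)=\Psi(0)/\sqrt{I(0)}$ therefore changes by at most $e^{-\gamma R/2}$. By reflection, so does $(y^+,\p^+)(0)$, where $\p^+=(\psi^+)'/\sqrt{I^+}$.

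Finally $\mathcal W=\p y^+-y\p^+$. Given $y(0)$ and the right half of $q$, the variable $\mathcal W(0)$ is Gaussian with standard deviation $|y^+(0)|/2$. Thus $\P(|\mathcal W(0)|\le\delta)\le C\sqrt\delta$, and we may also assume $|\mathcal W(0)|\ge e^{-\eps R}$.

So each of the three variables $F(0)$ changes by an exponentially small amount, outside an event of exponentially small probability. All three have finite fourth moments, and the Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\end{document}
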